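\documentclass{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.6cm]{geometry}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\la}{\lambda}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ch}{\mathbb{CH}^n}
\newcommand{\Sg}{\Sigma}
\newcommand{\sg}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\s}{\mathcal{S}}
\newcommand{\be}{\mathcal{B}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\escpr}[1]{\langle #1\rangle}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
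\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Pansu's conjecture in hyperbolic Sasakian space forms]{Pansu spheres solve the isoperimetric problem\\ in the hyperbolic Sasakian space forms\\ of dimension at least five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^{2n+1}$, $n\geq 2$, be the sub-Riemannian model space of negative curvature, that is, the contact line bundle over the complex hyperbolic space $\ch$. We prove Pansu's conjecture in $M$: for every volume, the balls bounded by Pansu spheres are the only minimizers of the horizontal perimeter among all measurable sets. We also solve the isoperimetric problem for the whole family of invariant Riemannian metrics on $M$, which comprises the simply connected Sasakian space forms of $\phi$-sectional curvature $c<-3$ and the product $\ch\times\rr$. The proof is a maximum principle for the isoperimetric profile as a function of two variables, the volume and the curvature of the bundle. The boundary condition at infinite volume comes from the Jerison--Lee inequality.
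\end{abstract}

\maketitle

\section{Introduction}

Contact sub-Riemannian geometry has three model spaces in each odd dimension: the Heisenberg group $\mathbb{H}^n$, the sphere $\mathbb{S}^{2n+1}$, and a line bundle $(M,g_h)$ over the complex hyperbolic space $\ch$, which is the universal cover of the anti-de Sitter space. Each contains a family of rotational spheres of constant mean curvature, the \emph{Pansu spheres}. The central variational question is whether these spheres solve the \emph{isoperimetric problem}, in which one minimizes the perimeter among sets of given volume. In this paper we answer it for the model of negative curvature, in every dimension $2n+1\geq5$.

The question was raised by Pansu \cite{pansu} in $\mathbb{H}^1$, and by Hurtado and Rosales \cite[Sect.~6]{hr2} in the curved $3$-dimensional models. For a long time the available results needed additional hypotheses. Minimizers with $C^2$ boundary in dimension three were determined in \cite{rr2,hr2,hr4}. Sets lying in a vertical tube and containing a section of it were treated with calibrations by Ritor\'e \cite{ritore-cal} in $\mathbb{H}^n$, and by Hurtado and Rosales \cite{hr5} in $\mathbb{S}^3$. The latter work is our starting point. Very recently, Chen, Kao and Lien \cite{ckl1,ckl2,ckl3} have given a proof of the conjecture in all the groups $\mathbb{H}^n$, and Espinar and Mira \cite{em} have solved the Riemannian problem in $\mathrm{Nil}_3$. Both approaches use the Heisenberg dilations, which have no counterpart in negative curvature. On the hyperbolic side, the products of a real hyperbolic space and a line were studied by Hsiang and Hsiang \cite{hh} through symmetrization, and Kalaj \cite{kalaj} has recently given a proof that geodesic balls are isoperimetric in $\ch$. The usual symmetrizations are not available once the product is twisted.

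We prove two results for $n\geq2$. The manifold $M=\ch\times\rr$ carries homogeneous Riemannian metrics $g_\tau$, where $\tau\geq0$ is the curvature of the bundle. For $\tau>0$ they are, up to scaling, all the simply connected Sasakian space forms with $\phi$-sectional curvature less than $-3$. In Theorem~\ref{th:riem} we show that \emph{for every $\tau$ and every volume, the isoperimetric regions of $(M,g_\tau)$ are exactly the balls bounded by the rotational spheres $\s_{\la,\tau}$ of constant mean curvature}. In Theorem~\ref{th:sub} we show that \emph{the isoperimetric sets of $(M,g_h)$ are exactly the Pansu balls}. No regularity, symmetry or confinement is assumed. The case $\tau=0$ could also be deduced from \cite{kalaj} by symmetrization, but our proofs do not use the results of any of the preprints above.

Let us describe the method. Following Bavard and Pansu \cite{bp}, one would like to derive a differential inequality for the isoperimetric profile from the second variation. Our test function depends only on the angle function $a$, the vertical component of the unit normal. It is the analogue of a function used by Torralbo and Urbano \cite{tu} on rotational $2$-spheres, and by Espinar and Mira on arbitrary surfaces. In Proposition~\ref{prop:key} we estimate its second variation by the model value, a negative definite quadratic term, and a defect which only involves the mean value of $a^2$. Now this mean value is, in essence, the derivative of the area with respect to $\tau$. So we regard the profile as a function $I(V,\tau)$ of two variables. At a first contact with a rescaled model profile the defect has the good sign, as the time derivative does in the parabolic maximum principle.

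To produce a first contact we need the sharp behaviour of $I(V,\tau)-2nV$ as $V\to\infty$. We obtain it in Proposition~\ref{prop:large} from the sharp Sobolev inequality of Jerison and Lee \cite{jl} on the ideal boundary of $\ch$. This takes the place of the dilations. A link between isoperimetry and the Yamabe type of the boundary at infinity appears, in the real case, in \cite{hmr}. The sub-Riemannian inequality follows by letting $\tau\to\infty$. To discuss equality we borrow two ideas from \cite{ckl1,ckl2}: a given minimizer is approximated by solutions of penalized Riemannian problems, and it is recognized through the centres of its tangent spheres.

Section~\ref{sec:prelim} contains background material and Section~\ref{sec:spheres} describes the spheres. The second variation is estimated in Section~\ref{sec:second}, and sets of large volume are studied in Section~\ref{sec:large}. The main theorems are proved in Sections~\ref{sec:riem} and~\ref{sec:sub}.

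\section{Preliminaries}\label{sec:prelim}

Throughout the paper $n\geq2$, and $\omega:=\pi^n/n!$ is the volume of the unit ball of $\rr^{2n}$.

\subsection{The Riemannian metrics}
Let $(\ch,\hat g,J)$ have holomorphic sectional curvature $-4$, and let $\eta$ be a $1$-form with $d\eta=2\hat g(J\cdot,\cdot)$. On $M:=\ch\times\rr$ we consider the metrics
\[
g_\tau:=\hat g+(dt+\tau\eta)^2,\qquad\tau\geq0.
\]
A different choice of $\eta$ amounts to adding a function on $\ch$ to the coordinate $t$. The volume $V$ does not depend on $\tau$. The field $T:=\partial_t$ is a unit Killing field, and $Y_h$ denotes the component of a vector $Y$ orthogonal to $T$. We lift $J$ to $T^\perp$ and set $JT=0$. For $\tau>0$ the metric $\tau^2g_\tau$ is Sasakian with $\phi$-sectional curvature $-3-4/\tau^2$. The standard formulas for such metrics \cite{blair} give the following identities, which also hold for $\tau=0$:
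\begin{gather}
\bar\nabla_YT=\tau JY,\qquad(\bar\nabla_YJ)Z=\tau\big(\escpr{Z,T}Y-\escpr{Y,Z}T\big),\label{eq:conn}\\
\Ric(Y,Y)=2n\tau^2|Y|^2-(2n+2)(1+\tau^2)|Y_h|^2,\qquad R(e,Je)Z=2(1+\tau^2)JZ.\label{eq:curv}
\end{gather}
In the last one $e$ is a horizontal unit vector, $Z\perp e,Je$, and $R(Y,Z)=[\bar\nabla_Y,\bar\nabla_Z]-\bar\nabla_{[Y,Z]}$.

The holomorphic isometries of $\ch$ lift to isometries of $g_\tau$ preserving $T$ and $J$. These lifts form a transitive group $\mathcal{G}_\tau$ with isotropy $U(n)$. Sets related by $\mathcal{G}_\tau$ are called \emph{congruent}.

We write $A_\tau(\Om)$ for the perimeter of $\Om$ in $(M,g_\tau)$, and $N$ for the outer unit normal. The stretching $\Phi_c(x,t):=(x,ct)$ satisfies $\Phi_c^*g_{c\tau}=\hat g+c^2(dt+\tau\eta)^2$. Thus it conjugates $\mathcal{G}_\tau$ to $\mathcal{G}_{c\tau}$, and
\begin{equation}\label{eq:stretch}
V(\Phi_c\Om)=c\,V(\Om),\qquad A_{c\tau}(\Phi_c\Om)=\int_{\partial^*\Om}\sqrt{\escpr{N,T}^2+c^2|N_h|^2}.
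\end{equation}
Integrals over hypersurfaces are taken with respect to the Riemannian area, here that of $g_\tau$.

\subsection{The sub-Riemannian structure}
The sub-Riemannian metric $g_h$ is the restriction of $g_1$ to $\ker(dt+\eta)$. It is invariant under $\mathcal{G}_1$. The \emph{horizontal perimeter} $P(\Om)$ of a measurable set is the supremum of $\int_\Om\divv Y$ over the smooth horizontal fields with compact support and $|Y|\leq1$. If $A_1(\Om)<\infty$ we define, using the metric $g_1$,
\begin{equation}\label{eq:peps}
P_\eps(\Om):=\int_{\partial^*\Om}\sqrt{|N_h|^2+\eps^2\escpr{N,T}^2}=\eps\,A_{1/\eps}(\Phi_{1/\eps}\Om),\qquad\eps>0.
\end{equation}
This decreases to $P(\Om)$ as $\eps\to0$. Any set with finite volume and finite horizontal perimeter is an $L^1$ limit of smooth bounded sets whose horizontal perimeters converge to its own. This follows from the approximation theorem in \cite{fssc}, truncation and the coarea formula.

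\subsection{Geometry of hypersurfaces}\label{subsec:hyp}
Let $\Sg$ be a smooth hypersurface in $(M,g_\tau)$ with unit normal $N$, shape operator $S:=\bar\nabla N$ and mean curvature $H:=\tr S$. We set
\[
a:=\escpr{N,T},\qquad p:=1-a^2,\qquad X:=T-aN,\qquad U:=JN,\qquad q:=|S|^2+\Ric(N,N).
\]
The fields $X$ and $U$ are tangent and orthogonal, with $|X|^2=|U|^2=p$. If $\phi Y$ is the tangent part of $JY$, then $\phi U=aX$ and $\phi X=-aU$. From \eqref{eq:conn} we get
\begin{equation}\label{eq:basic}
\nabla a=SX-\tau U,\qquad\nabla_YX=\tau\phi Y-aSY,\qquad\nabla_YU=\tau aY+\phi SY.
\end{equation}
In particular $\divv X=-aH$ and $\divv U=2n\tau a$. As $T$ is a Killing field,
\begin{equation}\label{eq:jacobi}
\Delta a+qa=X(H).
\end{equation}
Where $p>0$ we denote $e_1:=U/\sqrt p$ and $e_2:=X/\sqrt p$. Their orthogonal complement $\mathcal{D}$ in $T\Sg$ is horizontal and $J$-invariant, of rank $2n-2$.

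Given a number $\la>1$ we use the notation
\[
\sg^2:=\la^2-1,\qquad D:=\la^2+\tau^2,\qquad k:=\frac{1+\tau^2}{D}\in(0,1),\qquad\ga:=1-kp,\qquad\mu:=H-2n\la.
\]
Note that $\sg^2=D(1-k)$ and $\ga=1-k+ka^2$. The fields $W:=\la X-\tau U$ and $K:=\tau X+\la U$ are orthogonal, with $|W|^2=|K|^2=Dp$. We define the symmetric tensors
\[
S_0:=\la\,\mathrm{Id}+k\,(U\otimes K-X\otimes W),\qquad B:=S-S_0.
\]
Then $\tr B=\mu$. The tensor $B$ is an analogue of the Abresch--Rosenberg differential \cite{ar}. Two of its components will play a special role:
\[
\ell_1:=B(U,K),\qquad\ell_2:=B(X,W).
\]
By \eqref{eq:basic}, for any smooth function $h=h(a)$,
\begin{equation}\label{eq:divW}
\nabla a=\ga W+BX,\qquad\divv(hW)=h'\ell_2+D(\ga ph'-2nah)-\la ah\mu.
\end{equation}
Finally, we introduce the functions
\[
\psi(a):=\int_0^a\frac{k\,dx}{1-k+kx^2},\qquad f(a):=1+a\psi(a)\geq1.
\]

\subsection{Minimizers}\label{subsec:min}
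We recall some standard facts, see \cite{maggi,morgan,ritore-book}. Since $(M,g_\tau)$ is homogeneous, it has isoperimetric regions of every volume. Suppose that a set $\Om$ of positive volume minimizes, among sets of finite volume, a functional
\[
A_\tau(\Om)-\Theta(V(\Om))-\int_\Om\mu,
\]
where $\Theta$ is smooth on $(0,\infty)$ and $\mu$ is smooth and bounded on $M$. We then call $\Om$ a \emph{minimizer}. It satisfies uniform density estimates, so it is bounded. Its boundary is the union of a smooth hypersurface $\Sg$, of area $|\Sg|=A_\tau(\Om)$, and a closed set of dimension at most $2n-7$. On $\Sg$ we have $H=\Theta'(V(\Om))+\mu$ and
\begin{equation}\label{eq:stab}
Q(u):=\int_\Sg\big(|\nabla u|^2-qu^2\big)\geq\Theta''(V(\Om))\Big(\int_\Sg u\Big)^2+\int_\Sg N(\mu)\,u^2
\end{equation}
for $u\in C_c^\infty(\Sg)$. There are cut-off functions $\chi_i\in C_c^\infty(\Sg)$ with values in $[0,1]$, such that $\chi_i\to1$ and $\int_\Sg|\nabla\chi_i|^2\to0$, see \cite[Lem.~3.1]{mr}. Inserting them in \eqref{eq:stab} gives $\int_\Sg|S|^2<\infty$. They also show that \eqref{eq:stab} holds for bounded, locally Lipschitz functions with $\nabla u\in L^2$, and that $\int_\Sg\divv Y=0$ for locally Lipschitz tangent fields with $Y\in L^2$ and $\divv Y\in L^1$. All the fields used below are $O(1+|S|)$ and have divergence $O(1+|S|^2)$.

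\section{Rotational spheres and Pansu spheres}\label{sec:spheres}

In this section we describe the candidates and compute their profile. Take polar coordinates around a point $o\in\ch$. If $\vartheta$ is the standard contact form of $\mathbb{S}^{2n-1}$ and $g'$ is the round metric on $\ker\vartheta$, then
\[
\hat g=dr^2+\sinh^2r\,g'+\sinh^2r\cosh^2r\,\vartheta^2,
\]
and we choose $\eta=\sinh^2r\,\vartheta$. Let $s:=\tanh r=|\eta|$. The ball of radius $r$ has volume $v=\omega\sinh^{2n}r$, and $s\,dv=2nv\,dr$. For $\la>1$ let $\tanh r_\la=1/\la$, and define
\begin{align*}
\be_{\la,\tau}&:=\Big\{r\leq r_\la,\ |t|\leq\int_r^{r_\la}\la s\sqrt{\frac{1+\tau^2s^2}{1-\la^2s^2}}\,dr\Big\},&\s_{\la,\tau}&:=\partial\be_{\la,\tau},\\
\be_\la&:=\Big\{r\leq r_\la,\ |t|\leq\int_r^{r_\la}\frac{\la s^2}{\sqrt{1-\la^2s^2}}\,dr\Big\},&\s_\la&:=\partial\be_\la.
\end{align*}
Their \emph{centre} is $(o,0)$. The set $\s_{\la,\tau}$ is a smooth $U(n)$-invariant sphere. The set $\be_\la$ is the limit of $\Phi_\eps(\be_{\la,1/\eps})$ as $\eps\to0$. The images of $\be_\la$ and $\s_\la$ under $\mathcal{G}_1$ are the \emph{Pansu balls} and \emph{Pansu spheres} of $(M,g_h)$.

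For a function $h$ on $[-1,1]$ we denote by $[h]$ its mean value with respect to the density $\rho(a):=p^{n-1}\ga^{-n-1}$. Since $(p^n\ga^{-n}h)'=(\ga ph'-2nah)\rho$, we have
\begin{equation}\label{eq:stein}
[\ga ph'-2nah]=0\qquad\text{for every smooth }h.
\end{equation}

\begin{proposition}\label{prop:spheres}
The sphere $\s=\s_{\la,\tau}$ in $(M,g_\tau)$ has the following properties.
\begin{itemize}
\item[(i)] For any function $h$ we have $\int_\s h(a)=2n\omega D^{-n}\int_{-1}^1h\rho\,da$.
\item[(ii)] $H=2n\la$ and $B=0$.
\item[(iii)] The function $E(\la,\tau):=|\s|-2n\la V(\be_{\la,\tau})$ is smooth and given by
\begin{equation}\label{eq:E}
E(\la,\tau)=2\int_{\{s<1/\la\}}\sqrt{(1+\tau^2s^2)(1-\la^2s^2)}\,dv.
\end{equation}
It satisfies $E_\la=-2nV(\be_{\la,\tau})$ and $\tau E_\tau-\la E_\la=[p]\,|\s|$.
\item[(iv)] $\partial_\la V(\be_{\la,\tau})=-[f]\,|\s|/\sg^2$, and $[f]=1+k[p]/(2n)$.
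\end{itemize}
\end{proposition}

\begin{proof}
By normalizing the gradient of the defining function we find
\begin{equation}\label{eq:normal}
a^2=\frac{1-\la^2s^2}{1+\tau^2s^2},\qquad N_h=s\,(\la\,\partial_r-\tau a\,J\partial_r).
\end{equation}
Hence $\sinh^2r=p/(D\ga)$, so that $v=\omega D^{-n}p^n\ga^{-n}$. The area element of each half of $\s$ is $dv/|a|$, and (i) follows.

Extend $N$ from a half of $\s$ by vertical translations. It is the sum of $\la s\,\partial_r$ and of multiples, by functions of $r$, of two Killing fields: $T$ and the generator of the centre of $U(n)$. Therefore $H=\la\divv(s\,\partial_r)=2n\la$, and $S(e,e)=\la s\coth r=\la$ for unit vectors $e\in\mathcal{D}$. The stabilizer $U(n-1)$ of a point acts on $\mathcal{D}$ and fixes $e_1,e_2$, so $B$ preserves $\mathcal{D}$ and vanishes there. By symmetry, $\ell_2$ and $K(a)=B(X,K)$ are functions of $a$. Integrating \eqref{eq:divW} and using (i) and \eqref{eq:stein} we get $\int_\s h'\ell_2=0$ for all $h$, so $\ell_2=0$. Since $\divv K=0$, the same argument gives $B(X,K)=0$. Thus $BX=0$, and $\tr B=0$ forces $B=0$.

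For (iii), put $x:=\sqrt{1+\tau^2s^2}$ and $y:=\sqrt{1-\la^2s^2}$. Then $|\s|=2\int(x/y)\,dv$ and $2nV(\be_{\la,\tau})=2\int\la s^2(x/y)\,dv$, which yields \eqref{eq:E} and the value of $E_\la$. Smoothness is seen by taking $\la s$ as the variable of integration. Moreover $(\tau\partial_\tau-\la\partial_\la)(xy)=x/y-y/x=p/|a|$, which gives the last identity.

Equation \eqref{eq:stein} with $h=\psi$ provides the value of $[f]$. With $h=a/\ga$ it reads $(2n+2)(1-k)[p/\ga]=2n+[p]$. From (i) and $\partial_\la k=-2\la k/D$ we deduce
\[
\partial_\la\log|\s|=-\frac{2\la}{D}\big(n+(n+1)k[p/\ga]\big)=-\frac{2n\la[f]}{\sg^2}.
\]
By (iii) we have $\partial_\la|\s|=2n\la\,\partial_\la V(\be_{\la,\tau})$, and (iv) follows.
\end{proof}

The volume of $\be_{\la,\tau}$ decreases from $\infty$ to $0$ as $\la$ runs over $(1,\infty)$, and $E$ is strictly convex in $\la$. For $\beta\in(0,1]$ we define the \emph{comparison profiles}
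\begin{equation}\label{eq:Ibeta}
\I_\beta(V,\tau):=\min_{\la>1}\big\{2n\la V+\beta E(\la,\tau)\big\}=\beta\,\I_1(V/\beta,\tau).
\end{equation}
They are smooth, increase with $\beta$, and tend to $\I_0:=2nV$ as $\beta\to0$. The minimum is attained when $V=\beta V(\be_{\la,\tau})$. For this value of $\la$, Proposition~\ref{prop:spheres} gives
\begin{equation}\label{eq:derivs}
\I_\beta=\beta|\s_{\la,\tau}|,\quad\partial_V\I_\beta=2n\la,\quad\partial_V^2\I_\beta=-\frac{2n\sg^2}{[f]\,\I_\beta},\quad(V\partial_V+\tau\partial_\tau)\I_\beta=[p]\,\I_\beta.
\end{equation}
In particular $\I_1(V,\tau)$ is the area of the sphere which encloses volume $V$.

\begin{proposition}\label{prop:rigid}
Fix $\la$ and $\tau$. Every unit vector of $(M,g_\tau)$ is an outer normal of exactly one sphere congruent to $\s_{\la,\tau}$. If $\Om$ is a minimizer and $B=0$ on $\Sg$, then $\partial\Om$ contains one of these spheres.
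\end{proposition}

\begin{proof}
The group $\mathcal{G}_\tau$ is transitive on the unit vectors with a given value of $a\in[-1,1]$. The outer normals of $\s_{\la,\tau}$ with this value form one $U(n)$-orbit, and their stabilizers in $\mathcal{G}_\tau$ lie in this copy of $U(n)$. This proves the first claim. The tensor $S_0$ only depends on $N$, so the equation $\bar\nabla_YN=S_0Y$ for $Y\perp N$ defines a smooth distribution of rank $2n$ on the unit tangent bundle. The lifts of the spheres are compact integral manifolds through every point. Hence a component of $\Sg$ is an open subset of one sphere. It is also closed in the complement, in that sphere, of the singular set of $\partial\Om$. This complement is connected and dense, and the claim follows.
\end{proof}

\section{An estimate for the second variation}\label{sec:second}

Here we estimate $Q(f)$, where $f=f(a)$. We allow the mean curvature to be nonconstant because this is needed in Section~\ref{sec:sub}. For Theorem~\ref{th:riem} the reader may take $\mu=0$.

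Let $B'$ be the restriction of the bilinear form $B$ to $\mathcal{D}$. Write $B_{ij}:=B(e_i,e_j)$, and let $\zeta_i$ be the component of $Be_i$ in $\mathcal{D}$, which is also that of $Se_i$. We define
\begin{gather*}
\mathcal{N}:=|B|^2-kp\,|B'|^2+\frac k\ga|BX|^2\geq\ga|B|^2,\qquad\dd:=\frac1{|\Sg|}\int_\Sg\big(a^2-[a^2]\big),\\
\mathcal{R}:=\int_\Sg\big(\la f|\mu|+f^2\mu^2+(1+|\psi|)f\,|X(\mu)|\big).
\end{gather*}
The positive and negative parts of $\dd$ are denoted by $\dd^\pm$. Terms involving the splitting of $T\Sg$ always carry a factor $p$, and are understood to vanish where $p=0$.

\begin{proposition}\label{prop:key}
There are constants $c_n,C_n>0$, depending only on $n$, with the following property. If $\Sg$ is the regular part of the boundary of a minimizer in $(M,g_\tau)$ and $\la>1$, then
\[
Q(f)+\frac{2n\sg^2}{[f]\,|\Sg|}\Big(\int_\Sg f\Big)^2+c_n\int_\Sg\mathcal{N}+kD\,\dd^+|\Sg|\leq C_n\big(D\,\dd^-|\Sg|+\mathcal{R}\big).
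\]
\end{proposition}

The proof consists in adding divergences until all the terms that are linear in $B$ disappear. We need three identities and an auxiliary function. The third identity is a variant of Yano's formula \cite{yano} for the field $JN$.

\begin{lemma}\label{lem:ident}
Let $m:=2n-2+\ga$ and $\mathcal{T}:=\tr(JB'JB')-|\zeta_1|^2+B_{11}\tr B'$. Then
\begin{align}
q&=2D\ga(n-kp)+|B|^2+2k(\ell_1-\ell_2)+2\la\mu,\label{eq:q}\\
\divv(BX)&=-a\big(|B|^2+2k\ell_1\big)+X(\mu)-\la a(2-\ga)\mu,\label{eq:BX}\\
p^{3/2}\divv(J\zeta_1)&=p\,\mathcal{T}+m\ell_1+\ga\ell_2-\la\ga p\mu.\label{eq:zeta}
\end{align}
Moreover, the field $p^{3/2}J\zeta_1$ extends smoothly to $\Sg$.
\end{lemma}

\begin{proof}
We have $|S_0|^2=2n\la^2+2Dk^2p^2$ and $\escpr{S_0,B}=\la\mu+k(\ell_1-\ell_2)$. By \eqref{eq:curv}, $\Ric(N,N)=2n\tau^2-(2n+2)Dkp$. This gives \eqref{eq:q}. Equation \eqref{eq:BX} comes from $\divv(BX)=\Delta a-\divv(\ga W)$ together with \eqref{eq:jacobi}, \eqref{eq:divW} and \eqref{eq:q}. The last assertion holds because $p^{3/2}J\zeta_1=p\,\phi SU-aS(U,U)X+aS(U,X)U$.

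Let $\Pi$ be the projection onto $\mathcal{D}$ and $J':=J\Pi$, so that $J\zeta_1=J'Se_1$. By \eqref{eq:basic},
\[
\sqrt p\,\Pi\nabla_Ye_1=\tau a\,\Pi Y+J'SY,\qquad\sqrt p\,\Pi\nabla_Ye_2=\tau J'Y-a\,\Pi SY,
\]
and $\sqrt p\,\escpr{\nabla_Ye_1,e_2}=a\escpr{Y,\zeta_1}$ when $Y\in\mathcal{D}$. Let $S'$ be the restriction of $S$ to $\mathcal{D}$, and let $\{E_i\}$ be an orthonormal basis of $\mathcal{D}$. We compute $\sqrt p\,\divv(J'Se_1)$ by differentiating each factor in turn.

The derivative of $e_1$ contributes $\tr(JS'JS')+a\escpr{J\zeta_2,\zeta_1}$. By the Codazzi equation and \eqref{eq:curv}, that of $S$ contributes
\[
-\sqrt p\sum_i(\nabla_{E_i}S)(JE_i,e_1)=-\frac{\sqrt p}2\sum_i\escpr{R(E_i,JE_i)N,e_1}=-(2n-2)Dkp.
\]
For the derivative of $J'$ we write $Se_1=S_{11}e_1+S_{12}e_2+\zeta_1$. Since $(\nabla_YJ')e_j=-J'\nabla_Ye_j$, the first two summands contribute $S_{11}\tr S'+(2n-2)\tau S_{12}$. By \eqref{eq:conn} we have $\escpr{(\nabla_{E_i}J')\zeta_1,E_i}=0$, so the third one contributes
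\[
-\sqrt p\,\escpr{J\zeta_1,\nabla_{e_1}e_1+\nabla_{e_2}e_2}=-|\zeta_1|^2+a\escpr{J\zeta_1,\zeta_2}.
\]
Altogether,
\[
\sqrt p\,\divv(J\zeta_1)=\tr(JS'JS')-|\zeta_1|^2+S_{11}\tr S'+(2n-2)(\tau S_{12}-Dkp).
\]
We substitute $S'=\la\,\mathrm{Id}+B'$, $S_{11}=\la(1+kp)+B_{11}$ and $S_{12}=\tau kp+B_{12}$. The right side becomes $\mathcal{T}+(2n-2)(\la B_{11}+\tau B_{12})-\la\ga\tr B'$. Finally, $\ell_1=p(\la B_{11}+\tau B_{12})$ and $\ell_1+\ell_2=\la p(\mu-\tr B')$, which gives \eqref{eq:zeta}.
\end{proof}

\begin{lemma}\label{lem:h}
Let $b:=[a^4]/[a^2]\in(0,1)$. There is a smooth odd function $h$ on $[-1,1]$ such that
\begin{equation}\label{eq:h}
\ga ph'-2nah=k^2a^2(b-a^2),\qquad0\leq h'\leq k\min\{1,3\ga\}.
\end{equation}
\end{lemma}

\begin{proof}
The function $h(a):=k^2\ga^np^{-n}\int_a^1x^2(x^2-b)\rho(x)\,dx$ solves the equation. It is smooth at $a=1$, and it is odd by the choice of $b$. The even function $z:=h'/k$ vanishes at $0$. We divide the equation by $a$ and differentiate to obtain
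\[
a\ga p\,z'=Zz-ka^2(3a^2-b),\qquad Z:=1-k+(2n+1-2k)a^2+3ka^4.
\]
The homogeneous equation is solved by $z_0:=a\ga^{n-1}p^{-n-1}$. On $(0,1)$ the quotient $z/z_0$ first increases and then decreases, and it tends to $0$ at both ends. So $z\geq0$.

At a positive maximum of $z$ on $[0,1]$ we have $pz'=0$, and so $z\leq3ka^4/Z\leq1$. At a positive maximum of $z/\ga$ we have $a\ga pz'=2ka^2pz$. Since $Z-2ka^2p\geq(2n+1-4k)a^2\geq a^2$, at that point $z\leq3ka^2\leq3\ga$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We write $\simeq$ when two integrals differ by at most $C_n\mathcal{R}$.

\emph{Step 1: the terms of order zero.} By \eqref{eq:jacobi},
\[
qf^2-|\nabla f|^2+\divv\big(\psi(1+f)\nabla a\big)=q+\Gamma|\nabla a|^2+\psi(1+f)X(\mu),
\]
where $\Gamma:=2\psi'-a^2\psi'^2=k/\ga+k(1-k)/\ga^2$. By \eqref{eq:divW} we have $|\nabla a|^2=D\ga^2p+2\ga\ell_2+|BX|^2$ and, with $\psi$ in place of $h$,
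\begin{equation}\label{eq:intf}
2nD\int_\Sg(f-1)=\int_\Sg\Big(Dkp+\frac k\ga\ell_2-\la a\psi\mu\Big).
\end{equation}
When we combine these formulas with \eqref{eq:q}, the terms in $\ell_2$ cancel, and we get
\begin{align*}
-Q(f)-4n\sg^2\int_\Sg f\simeq{}&\int_\Sg\big(|B|^2+\Gamma|BX|^2+2k\ell_1\big)\\
&+D\int_\Sg\big(k^2a^4+k(2n+2-3k)a^2-2(n+k)(1-k)\big).
\end{align*}
Now we add $\int_\Sg\divv(hW)=0$, with $h$ as in Lemma~\ref{lem:h}. This produces the term $h'\ell_2$ and replaces $k^2a^4$ with $k^2ba^2$. The coefficient of $a^2$ becomes
\[
\kappa:=k(2n+2-3k+kb)\in[3k,2n+2].
\]
Equation \eqref{eq:stein} applied to the function $a$ gives
\begin{equation}\label{eq:a2}
(2n+1-2k+kb)\,[a^2]=1-k.
\end{equation}
Hence $\kappa[a^2]-2(n+k)(1-k)=-2n(1-k)[f]$. Therefore the number
\[
\Lambda:=-Q(f)-4n\sg^2\int_\Sg f+2n\sg^2[f]\,|\Sg|-\kappa D\,\dd\,|\Sg|
\]
satisfies
\begin{equation}\label{eq:L1}
\Lambda\simeq\int_\Sg\big(|B|^2+\Gamma|BX|^2+2k\ell_1+h'\ell_2\big).
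\end{equation}

\emph{Step 2: the linear terms.} Define functions of $a$ by
\[
y:=\frac{h'}\ga\in[0,3],\qquad G:=\frac1m\int_0^a(2k-my),\qquad F:=1-aG,\qquad\theta:=\frac{2kp}m\leq kp.
\]
Since $m'=2ka$, we have $G'=2kF/m-y$. We add to \eqref{eq:L1} the integral of the divergence of
\[
G\,BX-\frac{2kF}m\,p^{3/2}J\zeta_1.
\]
Note that $\escpr{BX,\nabla a}=|BX|^2+\ga\ell_2$ and $\escpr{J\zeta_1,\nabla a}=\sqrt p\,\escpr{J\zeta_1,\zeta_2}$. By \eqref{eq:BX} and \eqref{eq:zeta}, the coefficient of $\ell_1$ becomes $2k-2kaG-2kF=0$, and that of $\ell_2$ becomes $h'+\ga G'-2k\ga F/m=0$. Thus $\Lambda\simeq\int_\Sg\mathcal{Q}$, where
\[
\mathcal{Q}:=F\big(|B|^2-\theta\,\mathcal{T}\big)-\chi\escpr{J\zeta_1,\zeta_2}+\Big(\Gamma-y+\frac{2kF}m\Big)|BX|^2
\]
and $\chi:=\sqrt p\,(2kFp^{3/2}/m)'=\theta\big(pF'-a\theta F-3aF\big)$.

\emph{Step 3: positivity.} By parity we may estimate the coefficients for $a\geq0$. There $m$ is increasing, so $-3a\leq G\leq2ka/m\leq a$. As $ka^2\leq\ga$ and $m\geq2+\ga$, this gives $\max\{p,1/3\}\leq F\leq4$. From $F'=-G-2kaF/m+ay$ we get $-a(1+\theta)F\leq pF'\leq6aF$. Hence $|\chi|\leq6apF\leq3F$.

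Next, $\tr(JB'JB')\leq|B'|^2$ and
\[
B_{11}\tr B'=B_{11}(\mu-B_{22})-B_{11}^2\leq\tfrac12B_{22}^2+\tfrac12\mu^2.
\]
Since $|B|^2-|B'|^2=2|\zeta_1|^2+2|\zeta_2|^2+B_{11}^2+2B_{12}^2+B_{22}^2$ and $1-\theta\geq\ga$, the first two terms of $\mathcal{Q}$ add up to at least
\[
F\ga|B'|^2+\tfrac14F\big(|B|^2-|B'|^2\big)-2\mu^2\geq\tfrac1{12}\big(|B|^2-kp|B'|^2\big)-2\mu^2.
\]
By \eqref{eq:h}, the quantity $k/\ga-y$ is nonnegative, and it is at least $k/(2\ga)$ if $\ga\leq1/6$. If $\ga\geq1/6$ then $2kF/m\geq k/(18n\ga)$. We conclude that
\begin{equation}\label{eq:L2}
\Lambda\geq c_n\int_\Sg\mathcal{N}+\int_\Sg\frac{k(1-k)}{\ga^2}|BX|^2-C_n\mathcal{R}.
\end{equation}

\emph{Step 4: the mean value of $f$.} By completing a square,
\begin{equation}\label{eq:L3}
Q(f)+\frac{2n\sg^2}{[f]\,|\Sg|}\Big(\int_\Sg f\Big)^2+\Lambda+\kappa D\,\dd\,|\Sg|=\frac{2n\sg^2}{[f]\,|\Sg|}\Big(\int_\Sg(f-[f])\Big)^2.
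\end{equation}
From \eqref{eq:intf} and the value of $[f]$ we get
\[
2n\int_\Sg(f-[f])=-k\,\dd\,|\Sg|+\frac kD\int_\Sg\frac{\ell_2}\ga-\frac\la D\int_\Sg a\psi\mu.
\]
We have $|\ell_2|\leq\sqrt D\,|BX|$, $|\dd|\leq1$, $[f]\geq1$ and $3\leq2n$. So, by the Cauchy--Schwarz inequality, the right side of \eqref{eq:L3} is at most
\begin{equation}\label{eq:L4}
kD\,|\dd|\,|\Sg|+\int_\Sg\frac{k(1-k)}{\ga^2}|BX|^2+\mathcal{R}.
\end{equation}
The proposition follows from \eqref{eq:L2}, \eqref{eq:L3}, \eqref{eq:L4} and the bounds on $\kappa$.
\end{proof}

\section{Sets of large volume}\label{sec:large}

Let $I(V,\tau)$ be the isoperimetric profile of $(M,g_\tau)$. In this section we show that it agrees with the profile of the spheres to second order at infinity.

\begin{proposition}\label{prop:large}
Given $\beta\in(0,1)$ and $\tau_0\geq0$, there is $V_0$ such that $I(V,\tau)\geq\I_\beta(V,\tau)$ for all $V\geq V_0$ and $\tau\in[0,\tau_0]$.
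\end{proposition}

We use horospherical coordinates $\ch=\rr\times\mathbb{H}^{n-1}$, and in this section $r$ denotes the first coordinate. Points of $\mathbb{H}^{n-1}$ are written $(z,w)\in\mathbb{C}^{n-1}\times\rr$, with $z_j=x_j+iy_j$. If $\vartheta:=dw+\sum(x_j\,dy_j-y_j\,dx_j)$, then
\[
\hat g=dr^2+e^{2r}|dz|^2+e^{4r}\vartheta^2,
\]
and we take $\eta=e^{2r}\vartheta$. The volume element is $e^{2nr}dr\,dz\,dw$, so that $\divv\partial_r=2n$.

We need two facts about $\mathbb{H}^{n-1}$, which has homogeneous dimension $2n$. Let $\nabla_H$ be the gradient along the fields $\partial_{x_j}+y_j\partial_w$ and $\partial_{y_j}-x_j\partial_w$, and let $2^*:=2n/(n-1)$. The theorem of Jerison and Lee \cite{jl} says that
\begin{equation}\label{eq:JL}
\|\nabla_H\varphi\|_2^2\geq(n-1)^2(2n\omega)^{1/n}\|\varphi\|_{2^*}^2
\end{equation}
on the completion of $C_c^\infty$ for the norm on the left. To check the constant, note that the extremal $\varphi_0=((1+|z|^2)^2+4w^2)^{(1-n)/2}$ satisfies $-\Delta_H\varphi_0=4(n-1)^2\varphi_0^{2^*-1}$ and $\int\varphi_0^{2^*}=2n\omega/4^n$. Second, the operator $\Delta_H^{-1}\divv_H$ is the convolution with a homogeneous kernel of degree $1-2n$, smooth away from the origin. So it maps finite measures boundedly into weak $L^{2n/(2n-1)}$, see \cite{folland}.

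Let $O\subset\ch$ be a smooth bounded open set with outer unit normal $\nu$. Write the projection of $\nu$ onto $\ker\vartheta$ as $\nu'=\nu_r\partial_r+\nu_H$, with $\nu_H\perp\partial_r$, and put
\[
P'(O):=\int_{\partial O}|\nu'|,\qquad\E:=P'(O)-2n|O|=\int_{\partial O}\big(|\nu'|-\nu_r\big).
\]

\begin{lemma}\label{lem:base}
For any $\delta>0$ there is $C>0$ such that every set $O$ as above satisfies
\[
|O|\leq(1+\delta)\Big(\frac{\E}{n\omega^{1/n}}\Big)^{\frac n{n-1}}+C\,\E.
\]
\end{lemma}

\begin{proof}
We may replace $1+\delta$ in the conclusion with any factor that tends to $1$ as $\delta\to0$. Let $\delta<1$. Choose $R_1>0$ such that $e^{(n-1)r}>2$ and $e^{2nr}\leq(1+\delta)(e^{(n-1)r}-2)^{2^*}$ for $r\geq R_1$, and let $R:=R_1/\delta$. The constants $C$ will depend only on $n$ and $\delta$. Let $L:=\partial O\cap\{0<r<R\}$ and $\E_0:=\int_L(|\nu'|-\nu_r)$. On $\mathbb{H}^{n-1}$ we consider the compactly supported function
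\[
\varphi(\xi):=(n-1)\int_0^R\mathbf{1}_O(r,\xi)\,e^{(n-1)r}\,dr.
\]
By the divergence theorem, $\nabla_H\varphi$ is the image under the projection $\pi:L\to\mathbb{H}^{n-1}$ of the measure with density $-(n-1)e^{-nr}\nu_H$. The Jacobian of $\pi$ is $e^{-2nr}|\nu_r|$.

Let $j(\xi)$ be the number of points of $\pi^{-1}(\xi)$ where $\nu_r\leq0$, and let $Y:=\{j\geq1\}$. The area formula gives $|Y|\leq\int j\leq\E_0$. For almost every $\xi$ the signs of $\nu_r$ alternate along $\pi^{-1}(\xi)$. So this fibre has at most $2j(\xi)$ points with $\nu_r>0$ if $\xi\in Y$, and at most one point if $\xi\notin Y$. Define
\[
L_1:=\{\nu_r>0,\ |\nu_H|\leq\delta\nu_r\}\cap L\setminus\pi^{-1}(Y).
\]
Where one of these two inequalities fails we have $|\nu'|\leq C(|\nu'|-\nu_r)$. On the rest of $L\setminus L_1$ the integral of $|\nu_H|$ is at most $2e^{2nR}\int j$. Thus $\int_{L\setminus L_1}|\nu_H|\leq C\E_0$.

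We split $\nabla_H\varphi=G_1+G_2$, where $G_1$ is the contribution of $L_1$. The measure $G_2$ has mass at most $C\E_0$. Since $\pi$ is injective on $L_1$, the field $G_1$ is bounded and
\[
\|G_1\|_2^2=(n-1)^2\int_{L_1}\frac{|\nu_H|^2}{\nu_r}\leq(2+\delta)(n-1)^2\E_0.
\]
Put $\varphi_i:=\Delta_H^{-1}\divv_HG_i$, so that $\varphi=\varphi_1+\varphi_2$. The field $\nabla_H\varphi_1$ is the orthogonal projection of $G_1$ onto the closure of the horizontal gradients in $L^2$. By \eqref{eq:JL} and the weak type estimate,
\[
\frac1{2n}\int|\varphi_1|^{2^*}\leq\Big(\frac{(1+\delta)\E_0}{n\omega^{1/n}}\Big)^{\frac n{n-1}},\qquad\big|\{|\varphi_2|>1\}\big|\leq C\E_0^{\frac{2n}{2n-1}}.
\]

If $\xi\notin Y$, the set of $r\in(0,R)$ with $(r,\xi)\in O$ is an interval $(0,r_\xi)$, and $\varphi(\xi)=e^{(n-1)r_\xi}-1$. If in addition $|\varphi_2(\xi)|\leq1$ and $r_\xi>R_1$, then $e^{2nr_\xi}\leq(1+\delta)\varphi_1(\xi)^{2^*}$. Over the points of $Y\cup\{|\varphi_2|>1\}$ we bound the volume element by $e^{2nR}$. As $1<\frac{2n}{2n-1}<\frac n{n-1}$, Young's inequality yields
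\[
\big|O\cap\{R_1<r<R\}\big|\leq(1+\delta)^4\Big(\frac{\E_0}{n\omega^{1/n}}\Big)^{\frac n{n-1}}+C\E_0.
\]
The maps $(r,z,w)\mapsto(r+c,e^{-c}z,e^{-2c}w)$ are isometries preserving $\ker\vartheta$ and $\partial_r$. So the same estimate holds in each slab $\{c+iR<r<c+(i+1)R\}$, $i\in\mathbb{Z}$. Its right side is superadditive in $\E_0$. Summing over $i$ and averaging over $c\in(0,R)$, we obtain it with $(1-\delta)|O|$ on the left and $\E$ in place of $\E_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Fix $\beta_1\in(\beta,1)$. The variable $s$ of Section~\ref{sec:spheres} is the function $s(v)=(1+(\omega/v)^{1/n})^{-1/2}$. By Lemma~\ref{lem:base} there is $c_0>0$ such that $\E/|O|\geq\min\{c_0,n(\beta_1\omega/|O|)^{1/n}\}$. Since $\sqrt{1+x}\leq1+x/2$, there is $v_1>0$ for which
\begin{equation}\label{eq:slice}
\tilde s(|O|)\,P'(O)\geq2n|O|,\qquad\text{where }\tilde s(v):=s\big(\max\{v,v_1\}/\beta_1\big).
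\end{equation}

By approximation it suffices to consider smooth bounded sets $\Om\subset M$ such that $t$ is a Morse function on $\partial\Om$. Let $V=V(\Om)$. The volume $v(t)$ of the slice $\Om_t\subset\ch$ is absolutely continuous. The gradient of $t$ in $g_\tau$ is $(1+\tau^2)\partial_t-\tau e^{-2r}\partial_w$. It has no divergence, has constant length $c:=\sqrt{1+\tau^2}$, and is orthogonal to $\ker\vartheta\cap\ker dt$. Let $N'$ be the projection of $N$ onto this distribution. Fubini's theorem and the divergence theorem give, for any function $u=u(t)$,
\[
\int_{\partial\Om}u\,|N'|=\int u\,P'(\Om_t)\,dt,\qquad\int_{\partial\Om}u\,\escpr{N,c^{-1}\bar\nabla t}=-c\int u\,v'\,dt.
\]
It follows that $A_\tau(\Om)\geq\int\sqrt{P'(\Om_t)^2+c^2v'^2}\,dt$.

Let $\bar v:=\max v$ and $\la:=1/\tilde s(\bar v)>1$. By \eqref{eq:slice} and the Cauchy--Schwarz inequality, the last integrand is at least $2n\la v+c\,|v'|\sqrt{1-\la^2\tilde s(v)^2}$. Therefore
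\[
A_\tau(\Om)-2n\la V\geq2c\int_0^{\bar v}\sqrt{1-\la^2\tilde s(v)^2}\,dv\geq c\,\big(\beta_1E(\la,0)-2v_1\big)^+.
\]
By \eqref{eq:E} we have $E(\la,\tau)\leq cE(\la,0)$, and $E(\la,0)\to\infty$ as $\la\to1$. Choose $\la_1>1$ with $(\beta_1-\beta)E(\la_1,0)\geq2v_1$. If $\la\leq\la_1$, then $A_\tau(\Om)\geq2n\la V+\beta E(\la,\tau)\geq\I_\beta(V,\tau)$. If $\la>\la_1$, then $A_\tau(\Om)\geq2n\la_1V$. For a fixed $\la_2\in(1,\la_1)$ and $V$ large, this exceeds $2n\la_2V+E(\la_2,\tau_0)\geq\I_\beta(V,\tau)$.
\end{proof}

\section{Isoperimetric property of the spheres $\s_{\la,\tau}$}\label{sec:riem}

We can now solve the Riemannian problem. The argument treats all the metrics $g_\tau$ at once.

\begin{theorem}\label{th:riem}
Let $n\geq2$ and $\tau\geq0$. Let $\Om\subset M$ be a measurable set with $0<V(\Om)<\infty$, and let $\la>1$ be such that $V(\be_{\la,\tau})=V(\Om)$. Then
\[
A_\tau(\Om)\geq A_\tau(\be_{\la,\tau}).
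\]
Equality holds if and only if $\Om$ is congruent to $\be_{\la,\tau}$ up to a null set.
\end{theorem}

\begin{proof}
We start with two elementary properties of $I$. First, it is continuous. The horospherical field $\partial_r$ has unit length and positive divergence, so intersecting with a set $\{r<c\}$ does not increase the perimeter. Hence $I$ is nondecreasing in $V$. By adding a small ball we get $I(V+\delta,\tau)\leq I(V,\tau)+\I_1(\delta,\tau)$. Continuity in $\tau$ holds because $|\eta|\leq1$ implies $g_{\tau'}\leq(1+|\tau-\tau'|)^2g_\tau$.

Second, fix $\tau_0\geq0$ and $\beta<1$. Then $I\geq\I_\beta$ for small $V$, uniformly in $\tau\in[0,\tau_0]$. Indeed, let $c_*$ be the Euclidean isoperimetric constant. Given $\delta>0$, take a partition of unity $\{\chi_i\}$ subordinate to almost Euclidean balls, with $\sum|\nabla\chi_i|\leq C_\delta$. Adding the Sobolev inequalities for the functions $\chi_i\mathbf{1}_\Om$ gives $I\geq(1-\delta)c_*V^{2n/(2n+1)}-C_\delta V$. On the other hand, the spheres become round as $\la\to\infty$, so that $\I_\beta\sim\beta^{1/(2n+1)}c_*V^{2n/(2n+1)}$.

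Now let $\beta$ be the largest number in $[0,1]$ such that
\begin{equation}\label{eq:below}
I\geq\I_\beta\quad\text{on }(0,\infty)\times[0,\tau_0].
\end{equation}
It is well defined because $I>2nV$, as we see by integrating $\divv\partial_r$ over an isoperimetric region. We claim that equality holds in \eqref{eq:below} at some point. If $\beta=1$ it holds everywhere, since $I\leq\I_1$. If $\beta<1$, then $I\geq\I_{(1+\beta)/2}$ outside a compact set, by the previous paragraph and Proposition~\ref{prop:large}. The claim then follows from continuity and the maximality of $\beta$.

Let $(V,\tau)$ be any point of equality, and let $\Om$ be any isoperimetric region of volume $V$ in $(M,g_\tau)$. It is a minimizer in the sense of Section~\ref{subsec:min}, with $\Theta=\I_\beta(\cdot,\tau)$ and $\mu=0$. Choose $\la$ with $V=\beta V(\be_{\la,\tau})$. By \eqref{eq:derivs} and \eqref{eq:stab},
\begin{equation}\label{eq:touch}
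|\Sg|=\beta|\s_{\la,\tau}|,\qquad H=2n\la,\qquad Q(f)+\frac{2n\sg^2}{[f]\,|\Sg|}\Big(\int_\Sg f\Big)^2\geq0.
\end{equation}
For $c\in(0,1]$ we have $c\tau\in[0,\tau_0]$. So \eqref{eq:stretch} and \eqref{eq:below} give
\[
\int_\Sg\sqrt{a^2+c^2p}\geq\I_\beta(cV,c\tau),
\]
with equality at $c=1$. Comparing the derivatives at $c=1$ and using \eqref{eq:derivs}, we obtain $\int_\Sg p\leq[p]\,|\Sg|$. This means that $\dd\geq0$.

Thus the right side in Proposition~\ref{prop:key} vanishes. By \eqref{eq:touch} we get $\mathcal{N}=0$, and so $B=0$. According to Proposition~\ref{prop:rigid}, $\partial\Om$ contains a sphere congruent to $\s_{\la,\tau}$. As $|\Sg|=\beta|\s_{\la,\tau}|$, we conclude that $\beta=1$ and that $\Om$ is the ball bounded by this sphere. In particular every point $(V,\tau)$ is a point of equality, and the argument applies to every isoperimetric region. Since $\tau_0$ is arbitrary, the theorem is proved.
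\end{proof}

\section{Isoperimetric property of the Pansu spheres}\label{sec:sub}

In this last section we prove Pansu's conjecture in $(M,g_h)$.

\begin{theorem}\label{th:sub}
Let $n\geq2$. Let $\Om\subset M$ be a measurable set with $0<V(\Om)<\infty$, and let $\la>1$ be the unique number with $V(\be_\la)=V(\Om)$. Then
\[
P(\Om)\geq P(\be_\la).
\]
Equality holds if and only if $\Om$ is a Pansu ball up to a null set.
\end{theorem}

\begin{proof}
For $\eps\geq0$ define
\[
\mathcal{P}_\eps(V):=\min_{\la>1}\Big\{2n\la V+2\int_{\{s<1/\la\}}\sqrt{(\eps^2+s^2)(1-\la^2s^2)}\,dv\Big\}.
\]
If $\eps>0$ this equals $\eps\,\I_1(V/\eps,1/\eps)$. Taking $\la s$ as the variable of integration we see that $V(\be_\la)$ decreases strictly from $\infty$ to $0$. So the computation in Proposition~\ref{prop:spheres}~(iii) shows that $\mathcal{P}_0(V(\be_\la))=P(\be_\la)$. The functions $\mathcal{P}_\eps$ are positive and concave, hence subadditive. Both $\mathcal{P}_\eps(V)$ and the optimal $\la$ are continuous in $(V,\eps)$. By Theorem~\ref{th:riem} and \eqref{eq:peps}, we have $P_\eps(F)\geq\mathcal{P}_\eps(V(F))\geq\mathcal{P}_0(V(F))$ for any set $F$ of finite volume and finite Riemannian perimeter. The inequality follows by letting $\eps\to0$ and approximating $\Om$ with smooth sets.

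Suppose from now on that $P(\Om)=\mathcal{P}_0(V(\Om))$.

\emph{Step 1: approximation by minimizers.} Choose smooth functions $u_j:M\to[-1,1]$, equal to $1$ outside a compact set, with $\|u_j-1+2\cdot\mathbf{1}_\Om\|_1\leq1/j$. For any $F$, the number $V(\Om)+\int_Fu_j$ differs from $V(F\triangle\Om)$ by at most $1/j$. Take $\delta_j>0$ with $\delta_j(1+\sup|du_j|_{g_1})\leq1/j$. There are smooth bounded sets $F_j$ and numbers $\eps_j'\in(0,1/j)$ such that $V(F_j\triangle\Om)\leq1/j$ and $P_{\eps_j'}(F_j)\leq\mathcal{P}_0(V(F_j))+\delta_j/j$. We minimize
\[
\mathcal{F}_j(F,\eps):=P_\eps(F)-\mathcal{P}_\eps(V(F))+\delta_j\Big(\eps^2+\int_Fu_j\Big)
\]
over sets $F$ of finite volume and $\eps\in[\eps_j',1]$.

A minimizing sequence has bounded volume and perimeter, so a subsequence converges locally. We cut its sets along large spheres, creating a perimeter which tends to $0$, so that the inner parts converge in $L^1$ and the outer parts lie in $\{u_j=1\}$. By Theorem~\ref{th:riem} and the subadditivity of $\mathcal{P}_\eps$, the inner parts still form a minimizing sequence. Hence a minimum $(\Om_j,\eps_j)$ exists. Comparison with $(F_j,\eps_j')$ gives
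\begin{equation}\label{eq:conv}
V(\Om_j\triangle\Om)\to0,\qquad\eps_j\to0,\qquad P_{\eps_j}(\Om_j)-\mathcal{P}_{\eps_j}(V(\Om_j))\to0.
\end{equation}

\emph{Step 2: the tensor $B$ tends to zero.} We drop the index $j$ from the geometric quantities. Put $\tau:=1/\eps_j$ and identify $\Om_j$ with $\Phi_\tau\Om_j$. This set is a minimizer in $(M,g_\tau)$, with $\Theta=\I_1(\cdot,\tau)$ and $\mu=-\delta_ju_j$. We use the notation of Section~\ref{subsec:hyp} with the number $\la_j$ such that $2n\la_j=\Theta'$. Then $\la_j\to\la>1$ and $k\to1$. Let $\alpha:=\tau a$, and denote by $\escpr{\cdot}_j$ the mean value over $\Sg$. Constants $C$ will not depend on $j$. We have
\[
D\ga=\sg^2+(1+\eps_j^2)\alpha^2,\qquad|\psi|\leq C\tau,\qquad f\leq C(1+|\alpha|),\qquad|\mu|+|\bar\nabla\mu|+\tau|T(\mu)|\leq3/j.
\]
Since $X=pT-aN_h$, it follows that $\tau|X(\mu)|\leq C(1+|\alpha|)/j$. By \eqref{eq:a2} we have $D[a^2]\leq\sg^2$, so $\escpr{\alpha^2}_j\leq\sg^2+D\dd^+$. Thus $\mathcal{R}\leq o(1)(1+D\dd^+)|\Sg|$. In the same way, \eqref{eq:stab}, \eqref{eq:derivs} and \eqref{eq:conv} give
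\begin{equation}\label{eq:almost}
Q(f)+\frac{2n\sg^2}{[f]\,|\Sg|}\Big(\int_\Sg f\Big)^2\geq-o(1)(1+D\dd^+)|\Sg|.
\end{equation}

Next we use that $\eps$ may be increased. By \eqref{eq:peps} and \eqref{eq:derivs}, at $\eps=\eps_j$ we have $\eps\partial_\eps P_\eps=\escpr{a^2}_jP_\eps$ and $\eps\partial_\eps\mathcal{P}_\eps=[a^2]\mathcal{P}_\eps$. So the inequality $\partial_\eps\mathcal{F}_j\geq0$ reads
\[
\dd\,P_{\eps_j}(\Om_j)\geq-[a^2]\big(P_{\eps_j}(\Om_j)-\mathcal{P}_{\eps_j}(V(\Om_j))\big)-2\delta_j\eps_j^2.
\]
Hence $D\dd^-\to0$. Proposition~\ref{prop:key} and \eqref{eq:almost} now yield
\begin{equation}\label{eq:small1}
D\dd\to0,\qquad\escpr{\alpha^2}_j\leq C,\qquad\escpr{\mathcal{N}}_j\to0.
\end{equation}
Note that $|\ell_i|\leq\la_jp|B_{ii}|+\tau|BX|\leq C\sqrt{(1+\alpha^2)\mathcal{N}}$. Moreover, $\Lambda\leq o(1)|\Sg|$ by \eqref{eq:L3}, \eqref{eq:L4} and \eqref{eq:almost}, because $1-k\leq\ga$. From \eqref{eq:L1} and \eqref{eq:small1} we infer that
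\begin{equation}\label{eq:small2}
\escpr{|\ell_1|+|\ell_2|+|B|^2}_j\to0.
\end{equation}

\emph{Step 3: a Poincar\'e inequality.} Fix $R\geq2\la$. Let $\xi:=1-\alpha^2/R^2$ and $\Sg_R:=\{\xi>0\}$. On $\Sg_R$ we have $\tau^2|BX|^2\leq C_R\,\mathcal{N}$. By \eqref{eq:jacobi},
\[
\Delta\xi+q\xi=q\Big(1+\frac{\alpha^2}{R^2}\Big)-\frac{2|\nabla\alpha|^2+2\alpha\tau X(\mu)}{R^2}.
\]
By \eqref{eq:q}, \eqref{eq:divW}, \eqref{eq:small1} and \eqref{eq:small2}, up to an error whose norm in $L^1(\Sg_R)$ is $o(|\Sg|)$, this equals
\[
(\sg^2+\alpha^2)\Big(2n-2+\frac{(2n-4)\alpha^2-2\sg^2}{R^2}\Big)\geq\sg^2.
\]
Let $w_j$ be uniformly bounded, locally Lipschitz functions on $\{|\alpha|\leq R\}$ with $\nabla w_j\in L^2$ and $\int_\Sg\xi^+w_j=0$. Integration by parts gives
\[
Q(\xi^+w_j)=\int_{\Sg_R}\big(\xi^2|\nabla w_j|^2-w_j^2\,\xi(\Delta\xi+q\xi)\big).
\]
So \eqref{eq:stab} implies
\begin{equation}\label{eq:poincare}
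\sg^2\escpr{\xi^+w_j^2}_j\leq\escpr{(\xi^+)^2|\nabla w_j|^2}_j+o(1).
\end{equation}

\emph{Step 4: the centres.} We return to the coordinates of $(M,g_h)$. A unit normal at $x$ is described by the triple $(x,\nu,\alpha)$, where $\nu:=N_h/|N_h|$. By Proposition~\ref{prop:rigid} it is an outer normal of a unique image of $\Phi_\eps(\s_{\la,1/\eps})$ under $\mathcal{G}_1$. Call $\mathfrak{c}_{\eps,\la}(x,\nu,\alpha)$ the centre of that sphere. By \eqref{eq:normal}, on the sphere centred at $(o,0)$ we have
\[
s^2=\frac{1-\eps^2\alpha^2}{\la^2+\alpha^2},\qquad\nu=\frac{\la\partial_r-\alpha J\partial_r}{\sqrt{\la^2+\alpha^2}},\qquad t=\int_0^\alpha\frac{\la(1+\eps^2\la^2)\,dy}{(\la^2+y^2)(\la^2-1+(1+\eps^2)y^2)}.
\]
These expressions are smooth up to $\eps=0$, where they describe $\s_\la$ minus its poles. The group $\mathcal{G}_1$ is transitive on the pairs $(x,\nu)$, and $\mathfrak{c}$ is equivariant. Hence $\mathfrak{c}$ extends smoothly to $\eps=0$, and its derivatives with respect to $\nu$ and $\alpha$ are uniformly bounded when $|\alpha|\leq R$ and $\eps$ is small.

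Let $\Psi$ be a smooth function on $M$ with compact support, and let $\mathfrak{c}_j$ be the map $\mathfrak{c}_{\eps_j,\la_j}$ evaluated along $\Sg$. Along a tangent vector $Y$, the derivatives of the normals of $\Sg$ and of its tangent sphere differ by $BY$. This changes $\nu$ by $O(|BY|)$ and $\alpha$ by $\tau\escpr{BX,Y}$. As the centre is constant along the sphere,
\[
|\nabla(\Psi\circ\mathfrak{c}_j)|\leq C_{R,\Psi}\big(|B|+\tau|BX|\big)\quad\text{on }\Sg_R.
\]
By \eqref{eq:small1}, \eqref{eq:small2} and \eqref{eq:poincare}, there are bounded constants $m_j$ such that
\begin{equation}\label{eq:const}
\escpr{\xi^+(\Psi\circ\mathfrak{c}_j-m_j)^2}_j\to0.
\end{equation}

By \eqref{eq:conv} we have $P_{\eps_j}(\Om_j)\to P(\Om)$. Since $P\leq P_{\eps_j}$ and the perimeter in open sets is lower semicontinuous, the normalized area measures of the hypersurfaces converge narrowly to the normalized horizontal perimeter measure of $\Om$. As $\escpr{\alpha^2}_j\leq C$, a subsequence of the distributions of $(x,\nu,\alpha)$ converges to a probability measure, whose first marginal is that perimeter measure. Equation \eqref{eq:const} holds for all $\Psi$ and all large $R$. Therefore $\mathfrak{c}_{0,\la}$ is constant almost everywhere for the limit measure.

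It follows that the horizontal perimeter measure of $\Om$ is supported in a single Pansu sphere. Since the horizontal distribution is bracket generating, $\mathbf{1}_\Om$ is constant almost everywhere on each side of this sphere. As $0<V(\Om)<\infty$, the set $\Om$ is the enclosed Pansu ball.
\end{proof}

\begin{remarks}
1. The profile of $(M,g_h)$ is explicit. Letting $\tau\to\infty$ in Proposition~\ref{prop:spheres}~(i) we get
\[
P(\be_\la)=\frac{2n\,\pi^{n+1/2}\,\Gamma(n+\frac12)}{(n!)^2}\,(\la^2-1)^{-n-1/2},
\]
where $\Gamma$ is now Euler's function. The volume is determined by $dP(\be_\la)=2n\la\,dV(\be_\la)$ and $V(\be_\la)\to0$ as $\la\to\infty$.

2. Our method does not cover $n=1$. In that case the bundle $\mathcal{D}$ is trivial, and the ideal boundary carries no inequality like \eqref{eq:JL}.

3. The sign of $\dd$ was obtained from global minimality. For this reason the proof does not classify the closed stable hypersurfaces of constant mean curvature in these spaces.
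\end{remarks}

\end{document}
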